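\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Main Theorem}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Div}{\mathop{\mathrm{div}}}

\title[Flows with flips and conservative saddles]{Morse--Smale approximation of flows\\ with flips and conservative saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any closed surface, orientable or not, a $C^2$ vector field with nondegenerate singular points and zero divergence at its saddles is a $C^2$ limit of Morse--Smale vector fields. The same holds in $C^r$, for every $r\le\infty$, when the divergence vanishes at the saddles to order $r-1$. For arbitrary saddles, we show that the recurrence of a separatrix can be destroyed by a $C^r$-small perturbation unless its asymptotic direction lies in a fixed countable set.
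\end{abstract}
\maketitle

\section{Introduction}

On a non-orientable surface, a recurrent orbit may come back to a transversal with either orientation. The return map is then modelled on a circle exchange transformation (CET) with flips. Almost every exchange map with flips has a periodic point \cite{No}, but transitive ones exist \cite{G2}. Gutierrez, Lloyd, Medvedev, Pires and Zhuzhoma \cite{GLMPZ} showed that a transitive CET with $n$ subintervals and $f$ flips, $1\le f\le n$, exists exactly when $n+f\ge5$.

Their work is motivated by Peixoto's problem: are Morse--Smale vector fields $C^r$ dense on every closed surface? They are dense on orientable surfaces \cite{Pe}, on non-orientable surfaces of genus at most three (see \cite{Ma,G1}), and on all surfaces when $r=1$ \cite{Pu}. The question is open for $r\ge2$ in non-orientable genus at least four. Peixoto's perturbation is a twist, which pushes all orbits crossing a flow box to the same side. In the presence of flips the successive pushes can cancel, and Gutierrez and Pires \cite{GP1} found a family of twists that does not change the phase portrait at all. They later obtained a positive result assuming negative Lyapunov exponents along the recurrent set \cite{GP2}. Vector fields with zero divergence at the saddles were studied by Lloyd \cite{Ll}, who proved a $C^r$ closing lemma for them on the torus, for rotation numbers of bounded type.

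In this article we solve the $C^2$ problem, in every genus, for vector fields with zero divergence at the saddles. We also solve the $C^r$ problem, $r\le\infty$, under the corresponding condition on higher jets. Nothing is assumed about the recurrent set, its Lyapunov exponents or its arithmetic. This falls short of a full solution: for saddles with non-zero divergence we only show that persistent recurrence of a separatrix is confined to countably many types.

The proof uses a perturbation that moves a saddle across the orbits and leaves the holonomy unchanged. It acts only at the two ends of a long orbit segment, so there is no sum in which cancellation could occur. If the segment reverses orientation, its endpoint and the saddle move towards each other, and a saddle connection appears. Flips thus become a source of connections. Once the reversing returns have been excluded, a twist finishes the argument.

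This perturbation is a nonlinear version of the deformation of a flat surface that changes only its relative periods (see \cite{Zo}). Moving discontinuities while keeping the branches fixed is also the device used for piecewise contractions in \cite{NPR}. The induction on stabilized separatrices and saddle connections goes back to \cite{Pe} and \cite[Chapter 4]{PM}.

\section{Statement of the results}

Let $M$ be a closed connected surface and let $\X^r(M)$ be the space of $C^r$ vector fields on $M$, where $r$ is a positive integer or $\infty$. A singular point $p$ of $X$ is \emph{nondegenerate} if $\det DX(p)\ne0$, and it is a \emph{saddle} if $\det DX(p)<0$. A \emph{connection} is an orbit that is both an unstable and a stable separatrix of saddles. An orbit is \emph{non-trivially recurrent} if it lies in its own $\omega$-limit set and is neither singular nor closed.

A vector field is \emph{Morse--Smale} if it has finitely many singular points and closed orbits, all hyperbolic, every $\alpha$- and $\omega$-limit set is one of them, and there are no connections.

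\begin{definition}
Let $r<\infty$. A saddle $p$ of $X\in\X^r(M)$ is \emph{conservative to order $r$} if, for some smooth area form near $p$, the function $\Div X$ and its derivatives of order less than $r$ vanish at $p$. It is \emph{conservative to order $\infty$} if this holds for every finite $r$.
\end{definition}

Multiplying the area form by $e^\varphi$ adds $X\varphi$ to the divergence. Since $DX(p)$ is invertible, a linear function $\varphi$ removes the linear part of $\Div X$ at $p$. Hence \emph{a saddle is conservative to order $2$ if and only if the trace of $DX(p)$ is zero}. In general, in coordinates that diagonalize $DX(p)$, one can remove in this way every monomial other than the powers of $xy$. So conservativity to order $r$ is the vanishing of $\lceil r/2\rceil$ numbers.

\begin{theoremA}
Let $M$ be any closed surface and let $1\le r\le\infty$. Suppose that $X\in\X^r(M)$ has finitely many singular points, that it preserves a smooth area form near each degenerate one, and that its saddles are conservative to order $r$. Then $X$ is a $C^r$ limit of Morse--Smale vector fields.

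In particular, every $C^2$ vector field with nondegenerate singular points and zero divergence at its saddles is a $C^2$ limit of Morse--Smale vector fields.
\end{theoremA}

Let $\I$ be the set of $C^\infty$ vector fields whose singular points are hyperbolic and which have, near each saddle, a smooth first integral with a nondegenerate critical point at the saddle.

An unstable separatrix is \emph{stabilized} if it converges to a hyperbolic sink or to a hyperbolic attracting closed orbit. Stabilized stable separatrices are defined by reversing time. A stabilized separatrix remains stabilized under $C^1$-small perturbations.

The torus is covered by \cite{Pe}, so \emph{we assume from now on that $M$ is not a torus}. Every $C^\infty$ neighbourhood contains a $C^r$ neighbourhood for some finite $r$, so we may also take $r$ finite. The Main Theorem is then obtained in three steps:
\begin{itemize}
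\item[(i)] $X$ is a limit of fields in $\I$ (Theorem \ref{t:int});
\item[(ii)] every field in $\I$ is a limit of fields in $\I$ whose separatrices are all stabilized (Theorem \ref{t:stab});
\item[(iii)] every such field is a limit of Morse--Smale fields (Theorem \ref{t:ms}).
\end{itemize}
The result on arbitrary saddles is Theorem \ref{t:count}.

Besides the Kupka--Smale theorem, we use two classical facts.
\begin{itemize}
\item[(F1)] For a $C^2$ flow on $M$, every non-empty compact invariant set contains a singular point or a closed orbit \cite{Sc}. An $\omega$-limit set that contains a closed orbit is equal to it.
\item[(F2)] A non-trivially recurrent orbit crosses a simple closed transversal, which can be chosen in any neighbourhood of the closure of the orbit (see \cite[Chapter 2]{ABZ}).
\end{itemize}

\section{Moving a saddle}

We first reduce the problem to the class $\I$, and then describe the perturbations used within that class.

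\begin{theorem}\label{t:int}
A vector field satisfying the hypotheses of the Main Theorem is a $C^r$ limit of fields in $\I$.
\end{theorem}

\begin{proof}
On a small disc $D$ around a degenerate singular point, $X$ is the Hamiltonian field of a $C^{r+1}$ function. Perturb this function inside $D$ so that it becomes a smooth Morse function on a smaller concentric disc $D'$. If the perturbation is small, there are no singular points in $D\setminus D'$. Those in $D'$ are nondegenerate, and the saddles among them are conservative to every order. So we may assume that all singular points are nondegenerate. A small local perturbation makes those with positive determinant hyperbolic.

At a saddle, take coordinates $z=(x,y)$ in which the given area form is $dx\wedge dy$. Let $P$ be the Taylor polynomial of $X$ of degree $r$. By hypothesis $\Div P=0$, so $P$ is Hamiltonian, and its Hamiltonian has a nondegenerate critical point at $0$. Let $\chi$ be a bump function equal to $1$ near $0$, and replace $X$ by
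\begin{equation}\label{e:cut}
X+\chi(z/\delta)\,(P-X).
\end{equation}
The derivatives of $P-X$ of order $j\le r$ are $o(|z|^{r-j})$. Hence \eqref{e:cut} tends to $X$ in $C^r$ as $\delta\to0$, and no new singular point appears. Finally, approximate the resulting field by a smooth one that agrees with it near the saddles.
\end{proof}

Let $p$ be a saddle of $Y\in\I$. By the Morse lemma there are coordinates near $p$ in which $xy$ is a first integral. After exchanging $x$ and $y$ if necessary,
$$Y=\rho\,(x\,\partial_x-y\,\partial_y),\qquad \rho>0.$$
We may change the sign of either coordinate. After rescaling, we may assume that the chart contains $[-2,2]^2$ and that this square is as small in $M$ as we wish.

\begin{definition}
The set $N=\{|x|\le1,\ |y|\le1,\ |xy|\le\frac12\}$ is a \emph{box} at $p$. Its sides in $\{y=\pm1\}$ are the \emph{entrances}, and its sides in $\{x=\pm1\}$ are the \emph{exits}. They are parametrized by the \emph{height} $h=xy$. The rest of $\partial N$ consists of orbit arcs.

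Fix a smooth function $\beta$, equal to $1$ near $0$ and supported in $\{x^2+y^2<\frac14\}$. Put $H_t=xy+t\beta$. We let
$$Y_t=\rho\,\big(\partial_yH_t\,\partial_x-\partial_xH_t\,\partial_y\big)\quad\text{in }N,\qquad Y_t=Y\quad\text{outside }N,$$
and we say that $Y_t$ is obtained by \emph{moving $p$ to height $t$}.
\end{definition}

Clearly $Y_t\to Y$ in $C^\infty$ as $t\to0$, and $Y_t\in\I$ for small $t$.

\begin{lemma}\label{l:box}
For small $t$, the four separatrices of $p$ for $Y_t$ cross the entrances and exits at height $t$. An orbit that enters through $\{y=\epsilon\}$, $\epsilon=\pm1$, at a height $h\neq t$ leaves through $\{x=\epsilon\,\mathrm{sign}(h-t)\}$ at the same height $h$.
\end{lemma}

\begin{proof}
We have $dH_t=dH_0$ near $p$, and $dH_0\ne0$ elsewhere in $N$. So for small $t$ the only singular point in $N$ is $p$. The function $H_t$ is a first integral, it equals $t$ at $p$, and it equals $xy$ on $\partial N$. By continuity each separatrix crosses the same entrance or exit as for $t=0$, necessarily at height $t$.

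There is no closed orbit in $N$, since the only singular point has index $-1$. By the Poincar\'e--Bendixson theorem, every other orbit entering $N$ leaves it, and it does so at the same height. The exit it uses is constant on each of the two intervals $h<t$ and $h>t$. At $h=\pm\frac12$ the orbit is not perturbed, and this determines the exit.
\end{proof}

Thus, in the height coordinate, the passage through a box is the identity for every $t$. Only the choice of exit depends on $t$, and it changes only when $t$ crosses the height of the orbit. This has the following consequence.

\begin{lemma}\label{l:hol}
Move several saddles, in disjoint boxes, to heights given by a vector $t$. Consider an orbit arc of $Y_{t_0}$ between two transversals that avoid the interiors of the boxes. For $t$ near $t_0$, the holonomy germ of $Y_t$ along this arc is equal to that of $Y_{t_0}$.\qed
\end{lemma}

We also need the usual twists. Let $S$ be a transversal segment, and let $\psi$ be a diffeomorphism of $S$ which is close to the identity and equal to it near the endpoints. We can perturb the field inside a flow box ending at $S$ so that the transit map across the flow box is composed with $\psi$. The perturbation depends smoothly on $\psi$ and vanishes when $\psi$ is the identity. We call it the \emph{twist by $\psi$}.

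\section{Continuing an intersection}

We shall follow one intersection of a separatrix with a transversal along a path of vector fields. The lemma of this section prevents it from escaping to infinite time.

Let $Y_u$, $0\le u\le v$, be a continuous path in $\X^1(M)$ along which a saddle persists. Let $\gamma_u$ be the continuation of one of its unstable separatrices. We measure time on $\gamma_u$ from a point that depends continuously on $u$. Let $S$ be a compact segment or a circle, transversal to every $Y_u$.

A \emph{continued intersection} is a family of points $z_u\in\gamma_u$, interior to $S$, whose times $\ell_u$ depend continuously on $u$. By transversality, every interior intersection has a unique local continuation.

\begin{lemma}\label{l:cont}
Let $z_u$, $0\le u<v$, be a continued intersection. Suppose that $\omega(\gamma_v)$ contains a non-trivially recurrent orbit, and that either
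\begin{itemize}
\item[(a)] $z_u$ converges to an interior point of $S$ as $u\to v$, or
\item[(b)] $S$ is a circle.
\end{itemize}
Then the continued intersection extends to $u=v$.
\end{lemma}

\begin{proof}
The times $\ell_u$ are bounded below, because $S$ avoids the saddle. Suppose that they have a finite accumulation value $\ell$ as $u\to v$. The point of $\gamma_v$ at time $\ell$ is then an interior point of $S$. Its local continuation agrees with $z_u$ for some $u$ near $v$, and hence for all such $u$. So it suffices to rule out $\ell_u\to\infty$.

We choose a closed transversal $C$ that $\gamma_v$ crosses infinitely often. In case (a) we take it from (F2) and slide it along the flow so that it avoids $\lim z_u$. In case (b) we take $C=S$ if $\gamma_v$ crosses $S$ infinitely often. Otherwise $\omega(\gamma_v)$ is disjoint from $S$, and (F2) provides a $C$ disjoint from $S$.

For $u<v$ close to $v$, the circle $C$ is transversal to $Y_u$, and $z_u$ lies either always on $C$ or never on $C$. Since $C$ has no endpoints, the number of times that $\gamma_u$ meets $C$ up to time $\ell_u$ is locally constant, hence constant. If $\ell_u\to\infty$, this number would tend to infinity, by continuous dependence on finite arcs of $\gamma_v$.
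\end{proof}

\section{Stabilizing the separatrices}

This section is devoted to the central step of the proof.

\begin{theorem}\label{t:stab}
Every open set $\mathcal U\subset\X^r(M)$ that meets $\I$ contains a field of $\I$ whose separatrices are all stabilized.
\end{theorem}

Shrinking $\mathcal U$, we may assume that all its fields have the same number of singular points, all hyperbolic. Choose a field in $\mathcal U\cap\I$ with the largest possible number of stabilized separatrices. Let $\mathcal V\subset\mathcal U$ be a small open neighbourhood of it, on which all separatrices have continuations and the stabilized ones remain stabilized. Put $\W=\mathcal V\cap\I$, and call the remaining separatrices \emph{free}. By maximality,
\begin{equation}\label{e:max}
\text{no free separatrix is stabilized for any field in }\W.
\end{equation}
Connections are free. The property \eqref{e:max} is symmetric under time reversal. We shall show that there are no free separatrices.

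\begin{lemma}\label{l:cycle}
No field in $\W$ has a directed cycle of connections.
\end{lemma}

\begin{proof}
Suppose that $Y\in\W$ has a cycle $q_1\to\dots\to q_m\to q_1$, $m\ge1$. We may assume that the saddles $q_j$ are distinct. Take disjoint boxes at the $q_j$, so small that the cycle meets them only along the coordinate axes. Choose the signs of the coordinates so that the cycle enters each box through $\{y=1\}$ and leaves it through $\{x=1\}$.

Let $F$ be the composition, starting at $q_1$, of the holonomy germs from each exit to the next entrance, written in the height coordinates. Then $F(0)=0$. A small twist along one of the connections, by a map fixing $0$, makes $|F'(0)|\ne1$. Reversing time if necessary, we may assume that $|F'(0)|<1$.

Now move each $q_j$ to a small height $t_j<0$. By Lemma \ref{l:box}, the orbit at height $0$ follows the former cycle. It is a hyperbolic attracting closed orbit with return map $F$. Choose $t_2,\dots,t_m$ first. Then choose $t_1$ so small that the following holds for $|h|\le|t_1|$:
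\begin{itemize}
\item $|F(h)|\le\kappa|h|$, for a constant $\kappa<1$;
\item the orbit leaving the first box at height $h$ reaches the box of $q_j$ at a height of modulus less than $|t_j|$, for $j=2,\dots,m$.
\end{itemize}
The unstable separatrix of $q_1$ that belonged to the cycle now leaves its box at height $t_1$. It returns at the heights $F^n(t_1)>t_1$, $n\ge1$, so it keeps following the cycle and converges to the closed orbit. This contradicts \eqref{e:max}.
\end{proof}

\begin{lemma}\label{l:end}
If a field in $\W$ has a connection ending at $q$, then both unstable separatrices of $q$ are free.
\end{lemma}

\begin{proof}
By Lemma \ref{l:cycle} the connection starts at another saddle. Take a box at $q$ which the connection enters only once. Suppose that an unstable separatrix of $q$ is stabilized. The point $z$ at which it leaves the box lies in the basin of a hyperbolic attractor, and it still does after a small perturbation. Move $q$ to a small height $t$ of the appropriate sign. The incoming separatrix, which has height $0$, then leaves the box at $z$. It has become stabilized, contrary to \eqref{e:max}.
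\end{proof}

\begin{lemma}\label{l:rec}
Let $\gamma$ be a free unstable separatrix of a field in $\W$, and suppose that it is not a connection. Then $\omega(\gamma)$ contains a saddle and a non-trivially recurrent orbit.
\end{lemma}

\begin{proof}
Suppose first that $\omega(\gamma)$ is a closed orbit. Let $f$ be its return map, in a coordinate $h$ vanishing on the orbit. We may assume that $0<f^2(h)<h$ on an interval $(0,h_0]$ whose interior is crossed by $\gamma$. In particular $|f'(0)|\le1$.

Apply a small twist by a map $\psi$ with $\psi(0)=0$, $0<\psi'(0)<1$ and $|\psi(h)|\le|h|$. The new return map $g=\psi\circ f$ satisfies $|g'(0)|<1$ and $0<g^2(h)\le f^2(h)<h$ on $(0,h_0]$. The separatrix still crosses this interval, so it is now stabilized. This contradicts \eqref{e:max}.

Hence $\omega(\gamma)$ contains no closed orbit. It contains no sink or source either, so by (F1) it contains a saddle. As $\gamma$ is not a connection, every saddle of $\omega(\gamma)$ has an unstable separatrix lying in $\omega(\gamma)$. These separatrices are free, since otherwise $\gamma$ would enter the basin of a hyperbolic attractor.

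Let $U(\gamma)$ be the finite set of unstable separatrices in $\omega(\gamma)$ that are not connections. By Lemma \ref{l:cycle}, following connections inside $\omega(\gamma)$ must come to an end, so $U(\gamma)\ne\emptyset$. The same applies to each $\delta\in U(\gamma)$, and $U(\delta)\subset U(\gamma)$. Choose $\delta\in U(\gamma)$ with $U(\delta)$ of least cardinality, and take $\delta'\in U(\delta)$. Then $U(\delta')=U(\delta)$ contains $\delta'$, so $\delta'$ is non-trivially recurrent.
\end{proof}

\begin{definition}
A \emph{chain of length $k\ge1$} consists of distinct saddles $p_1,\dots,p_k$, connections $c_j$ from $p_j$ to $p_{j+1}$ for $1\le j<k$, and a free unstable separatrix $\gamma$ of $p_k$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{t:stab}]
Suppose that there is a free separatrix. Reversing time if necessary, we may take it to be unstable, so that chains exist. Choose $Y\in\W$ with a chain of the greatest possible length, denoted as in the definition. Then
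\begin{equation}\label{e:noconn}
\text{$\gamma$ is not a connection for any field in $\W$ that retains }c_1,\dots,c_{k-1}.
\end{equation}
Indeed, a connection to one of the $p_j$ would create a cycle, contrary to Lemma \ref{l:cycle}. A connection to any other saddle would give a longer chain, by Lemma \ref{l:end}.

By Lemma \ref{l:rec}, for all the fields in \eqref{e:noconn} the set $\omega(\gamma)$ contains a saddle and a non-trivially recurrent orbit. In particular Lemma \ref{l:cont} applies along paths of such fields. We contradict \eqref{e:noconn} in three steps.

\smallskip
\emph{Step 1: for the field $Y$, every saddle of $\omega(\gamma)$ belongs to the chain.}
Let $q\in\omega(\gamma)$ be another saddle. Take a box at $q$ disjoint from the $p_j$ and the $c_j$. The separatrix $\gamma$ enters it at non-zero heights $h_1,h_2,\dots$, and $\inf|h_m|=0$. So there are indices $m$, with $|h_m|$ arbitrarily small, such that $|h_m|<|h_j|$ for all $j<m$. Move $q$ to height $h_m$. By Lemma \ref{l:box}, the first $m-1$ passages keep their exits and their heights. At the next passage $\gamma$ converges to $q$, which contradicts \eqref{e:noconn}.

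\smallskip
Let $i$ be the least index with $p_i\in\omega(\gamma)$. Some stable separatrix $\sigma$ of $p_i$ lies in $\omega(\gamma)$. It is not $c_{i-1}$, because $p_{i-1}\notin\omega(\gamma)$. Hence it is none of the $c_j$.

Take disjoint boxes $N_j$ at the $p_j$, so small that the connections of the chain meet them only along the axes. Let $S$ be the entrance of $N_i$ through which $\sigma$ converges to $p_i$. Then $\gamma$ meets $S$ at non-zero heights that accumulate at $0$.

Let $g_j$ be the holonomy germ along $c_j$, from the exit of $N_j$ to the entrance of $N_{j+1}$. Choose the signs of the heights so that every $g_j$ is increasing. For small $t$, define $t_1,\dots,t_k$ by
$$t_i=t,\qquad t_{j+1}=g_j(t_j).$$
These are increasing functions of $t$. Move each $p_j$ to height $t_j$. The resulting field $Y_{0,t}$ retains all the connections $c_j$.

Fix $b<\frac12$ so small that $Y_{0,t}\in\W$ for $|t|\le b$, and that a short flow box $R$ ending at $S\cap\{|h|\le b\}$ avoids the connections $c_j$ of all these fields. The latter is possible because $\sigma$ is none of the $c_j$. Let $\phi\ge0$ be a smooth function supported in $(-b,b)$ and equal to $1$ on $[-b/2,b/2]$. Let $Y_{s,t}$ be obtained from $Y_{0,t}$ by the twist by $h\mapsto h+s\phi(h)$ in $R$. By compactness there is $s_0>0$ such that
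$$Y_{s,t}\in\W\qquad\text{for }|s|\le s_0,\ |t|\le b.$$
All these fields retain the $c_j$, so \eqref{e:noconn} applies to them. In particular, $\gamma$ never meets $S$ at height $t$.

Call an intersection of $\gamma$ with $S$ \emph{direct} if the holonomy along $\gamma$, from its first exit from $N_k$ to that intersection, is increasing in the height coordinates. Otherwise call it \emph{flipped}. This alternative is constant along a continued intersection.

\smallskip
\emph{Step 2: for $|s|\le s_0$, the field $Y_{s,0}$ has no flipped intersection with $|h|\le b$.}
Suppose that there is one, at height $h_0$. We treat the case $h_0>0$; the other is symmetric, with $t\le0$. Keep $s$ fixed, let $t$ increase from $0$ to $h_0$, and let $h(t)$ be the height of the continued intersection.

The separatrix leaves $N_k$ at height $t_k(t)$. By Lemma \ref{l:hol}, near any parameter value we have
$$h(t)=f(t_k(t)),$$
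where $f$ is a decreasing germ that does not depend on $t$. So $h(t)$ is decreasing. Since it is never equal to $t$,
$$t<h(t)\le h_0$$
for as long as it is defined. Being monotone and confined to $[0,h_0]$, it satisfies hypothesis (a) of Lemma \ref{l:cont} at every parameter value. It is therefore defined up to $t=h_0$, where the last inequality is absurd.

\smallskip
\emph{Step 3: the twist creates a connection.}
For the field $Y$, take an intersection of $\gamma$ with $S$ at a height $h_0$ with $|h_0|\le\min(s_0,b/4)$. We treat the case $h_0<0$; the other is symmetric, with $s\le0$. Keep $t=0$, let $s$ increase from $0$ to $|h_0|$, and let $h(s)$ be the height of the continued intersection. It never vanishes, so it stays negative.

Suppose that $h(s)\in[h_0,0)$. Consider the passages of $\gamma$ through the support of the twist, up to and including the one that ends at our intersection. Let $a_1,\dots,a_m$ be the heights at these passages before the twist acts. Let $D_j$ be the derivative of the holonomy from the end of the $j$th passage to the end of the last one, so that $D_m=1$. By the chain rule,
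$$h'(s)=\sum_{j=1}^m D_j\,\phi(a_j).$$
Each of these passages ends on $S$ at a height of modulus at most $b$. By Step 2, applied with the current value of $s$, all of them are direct. Hence every $D_j$ is positive. Moreover $a_m=h(s)-s$ has modulus at most $b/2$, so $\phi(a_m)=1$. Thus $h'(s)\ge1$.

It follows that $h(s)$ increases and remains in $[h_0,0)$. By Lemma \ref{l:cont} it is defined up to $s=|h_0|$. But then $h(|h_0|)\ge h_0+|h_0|=0$. This contradiction shows that there are no free separatrices.
\end{proof}

\section{Morse--Smale vector fields}

The last step is classical (see \cite[Chapter 4]{PM}), and we include it for completeness.

\begin{theorem}\label{t:ms}
A smooth field whose singular points are hyperbolic and whose separatrices are all stabilized is a $C^r$ limit of Morse--Smale fields.
\end{theorem}

\begin{proof}
By the Kupka--Smale theorem we may assume, after a small perturbation, that all closed orbits are hyperbolic. The separatrices remain stabilized, so there are no connections.

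Let $L$ be the $\omega$-limit set of an orbit. Suppose that it contains a saddle and is not reduced to it. Then $L$ contains an unstable separatrix, so the orbit enters the basin of a sink or of an attracting closed orbit, which is absurd. If $L$ contains a sink, a source or a closed orbit, it is equal to it. By (F1) there are no other possibilities. The same holds for $\alpha$-limit sets.

Suppose that there are infinitely many closed orbits. A sequence of distinct ones converges in the Hausdorff metric to a compact invariant set $L$. The basin of a sink, a source or a hyperbolic closed orbit, for the appropriate direction of time, is open and contains at most one closed orbit. So $L$ meets no such basin. Nor does $L$ contain a saddle, since it would then contain an unstable separatrix, which lies in a basin. This contradicts (F1).
\end{proof}

Theorems \ref{t:int}, \ref{t:stab} and \ref{t:ms} together prove the Main Theorem.

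The proof gives slightly more when $X$ is $C^3$, has nondegenerate singular points and has zero divergence at its saddles. With $P$ of degree two, the perturbation in \eqref{e:cut} has size $O(\delta^{1-\theta})$ in $C^{2+\theta}$. All later perturbations can be taken small in $C^3$. So $X$ is a limit of Morse--Smale fields in $C^{2+\theta}$ for every $\theta<1$.

\section{Arbitrary saddles}

In this section we drop every condition on the divergence. Suppose that $\chi(M)<0$, and identify the universal cover of $M$ with the hyperbolic plane.

Let $\gamma$ be a positive semi-orbit that crosses a simple closed transversal $C$ infinitely often. A lift of $\gamma$ crosses a nested sequence of lifts of $C$. These shrink to a point of the circle at infinity, called an \emph{asymptotic direction} of $\gamma$ (see \cite[Chapter 6]{ABZ}). This point is the limit of the lift of $\gamma$, so it does not depend on $C$.

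\begin{theorem}\label{t:count}
There is a countable set $E$ of points at infinity with the following property. Let $1\le r\le\infty$, and let $\gamma$ be a non-trivially recurrent unstable separatrix of a saddle of $X\in\X^r(M)$. Suppose that $\gamma$ has an asymptotic direction outside $E$. Then there are fields arbitrarily $C^r$-close to $X$ for which the $\omega$-limit set of the continuation of $\gamma$ contains no non-trivially recurrent orbit.
\end{theorem}

\begin{proof}
Fix a countable dense set of smooth vector fields. Each of them has at most countably many saddles. Let $E$ be the set of all asymptotic directions of their unstable separatrices.

Suppose that the conclusion fails for $X$ and $\gamma$. By (F2) there is a simple closed transversal $C$ that $\gamma$ crosses infinitely often. Take a convex neighbourhood of $X$ on which $C$ stays transversal, $\gamma$ has a continuation, and the $\omega$-limit set of that continuation always contains a non-trivially recurrent orbit. Join $X$ by a segment to a field $Y$ of the countable set lying in this neighbourhood.

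By case (b) of Lemma \ref{l:cont}, every intersection of $\gamma$ with $C$ can be continued along the whole segment. Hence a lift of $\gamma$ and its continuation for $Y$ cross the same lifts of $C$. They therefore have the same asymptotic direction, which belongs to $E$.
\end{proof}

\begin{remark}
We leave open the case of saddles with non-zero divergence and, for $r\ge3$, that of saddles with zero divergence which are not conservative to order $r$. The passage past such a saddle is not smooth across the separatrix, so the saddle cannot be moved without changing the holonomy, and Lemma \ref{l:hol} has no counterpart. Minimal exchange maps with flips form a set of positive Hausdorff dimension \cite{ST}, while Theorem \ref{t:count} leaves only countably many exceptional directions. We do not know whether any of these, for instance one coming from a self-induced map of \cite{GLMPZ}, is carried by a persistently recurrent separatrix.
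\end{remark}

\begin{thebibliography}{99}

\bibitem{ABZ} S.~Aranson, G.~Belitsky and E.~Zhuzhoma, \emph{Introduction to the qualitative theory of dynamical systems on surfaces}, Transl. Math. Monogr. 153, Amer. Math. Soc., 1996.

\bibitem{G1} C.~Gutierrez, \emph{Structural stability for flows on the torus with a cross-cap}, Trans. Amer. Math. Soc. \textbf{241} (1978), 311--320.

\bibitem{G2} C.~Gutierrez, \emph{Smooth nonorientable nontrivial recurrence on two-manifolds}, J. Differential Equations \textbf{29} (1978), 388--395.

\bibitem{GLMPZ} C.~Gutierrez, S.~Lloyd, V.~Medvedev, B.~Pires and E.~Zhuzhoma, \emph{Transitive circle exchange transformations with flips}, Discrete Contin. Dyn. Syst. \textbf{26} (2010); arXiv:0711.3821.

\bibitem{GP1} C.~Gutierrez and B.~Pires, \emph{On Peixoto's conjecture for flows on non-orientable $2$-manifolds}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1063--1074.

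\bibitem{GP2} C.~Gutierrez and B.~Pires, \emph{On $C^r$-closing for flows on orientable and non-orientable $2$-manifolds}, Bull. Braz. Math. Soc. \textbf{40} (2009), 553--576.

\bibitem{Ll} S.~Lloyd, \emph{On the closing lemma problem for the torus}, Discrete Contin. Dyn. Syst. \textbf{25} (2009), 951--962.

\bibitem{Ma} N.~Markley, \emph{The Poincar\'e--Bendixson theorem for the Klein bottle}, Trans. Amer. Math. Soc. \textbf{135} (1969), 159--165.

\bibitem{No} A.~Nogueira, \emph{Almost all interval exchange transformations with flips are nonergodic}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 515--525.

\bibitem{NPR} A.~Nogueira, B.~Pires and R.~Rosales, \emph{Asymptotically periodic piecewise contractions of the interval}, Nonlinearity \textbf{27} (2014), 1603--1610.

\bibitem{PM} J.~Palis and W.~de Melo, \emph{Geometric theory of dynamical systems}, Springer, 1982.

\bibitem{Pe} M.~Peixoto, \emph{Structural stability on two-dimensional manifolds}, Topology \textbf{1} (1962), 101--120.

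\bibitem{Pu} C.~Pugh, \emph{An improved closing lemma and a general density theorem}, Amer. J. Math. \textbf{89} (1967), 1010--1021.

\bibitem{Sc} A.~J.~Schwartz, \emph{A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds}, Amer. J. Math. \textbf{85} (1963), 453--458.

\bibitem{ST} A.~Skripchenko and S.~Troubetzkoy, \emph{On the Hausdorff dimension of minimal interval exchange transformations with flips}, J. London Math. Soc. \textbf{97} (2018); arXiv:1510.02362.

\bibitem{Zo} A.~Zorich, \emph{Flat surfaces}, Frontiers in number theory, physics, and geometry I, Springer, 2006, 437--583.

\end{thebibliography}

\end{document}
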